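\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\rH}{{\mathrm H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Tori in the stable range]{Rationality and linearizability of tori in the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite $p$-group $G$, we prove that all but finitely many stably rational tori split by $G$ are rational, and that all but finitely many stably linearizable $G$-actions on tori are linearizable. For an arbitrary finite group we prove a decomposition theorem and a cancellation theorem, both uniform in the dimension.
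\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}

This paper is about the gap between birational and stable birational equivalence of algebraic tori. Fix a finite group $G$ and a field $k$. A $G$-lattice $M$ defines a split torus
\[ T_M=\Spec(k[M]) \]
on which $G$ acts by group automorphisms; these are the actions that we consider. For a Galois extension $K/k$ with group $G$, it also defines the $k$-torus ${}^KT_M$, split by $K$, with character lattice $M$.

In both settings the stable theory is complete \cite{vosk}, \cite{EM}, \cite{CTS}. Let $X$ be a smooth projective $G$-equivariant toric compactification of $T_M$. Then ${}^KT_M$ is stably rational, and a faithful action on $T_M$ is stably linearizable, exactly when $\Pic(X)$ is a stably permutation module. This leaves the following.

\medskip
\noindent
{\bf Problem:}
{\it Is a stably rational torus rational? Is a stably linearizable action on a torus linearizable?}
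\medskip

The first question is the Zariski problem for tori, and Voskresenskii conjectured a positive answer \cite{vosk}. The conjecture holds in dimension at most 3 \cite{kun}, and in dimension 4 apart from ten cases left open in \cite{lemire}; see also \cite{HY}, \cite{lemire2}. For cyclic $G$, a decomposition going back to Chistov \cite{chistov} reduces it to the tori with character lattices $\Z[\zeta_e]$. Klyachko proved that these are rational when $e$ has at most two prime factors \cite{klyachko}, \cite{FvG}.

The second question is the part of the linearization problem of Kresch and Tschinkel \cite{KT} that cohomology does not see. Its answer is negative in general: an action of $C_2\times\mathfrak S_3$ on $\G_m^2$ is not linearizable \cite{isk}, but becomes so after multiplication by $\A^2$ \cite[Prop.~9.11]{LPR}. The general proof of stable linearizability adds a number of variables that grows with the dimension of the torus.

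Here we fix $G$ and let the dimension grow. We prove the following, over every field:
\begin{itemize}
\item If $G$ is a $p$-group, then both questions have a positive answer \emph{in all sufficiently large dimensions}. So there are at most finitely many exceptional lattices (Theorem~\ref{thm.pgroup}).
\item For every $G$, each stably rational torus is birational to a \emph{product of stably rational tori from a finite list}. The same holds for retract rational tori, and equivariantly (Theorem~\ref{thm.decomp}). Thus, for a given splitting field, Voskresenskii's conjecture is a statement about finitely many tori.
\item For every $G$ there is an integer $m$, \emph{independent of the dimension}, such that any two stably birational tori of equal dimension become birational after multiplication by $\A^m$. For $p$-groups one can take $m=4|G|$ (Theorem~\ref{thm.cancel}). This gives the birational classification of tori of split rank at least $m$, and solves the linearization problem for actions with $\rk M^G\ge m$ (Corollary~\ref{cor.rank}).
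\end{itemize}

The proofs rest on one finiteness statement. Modulo a fixed integer, a resolution of a lattice is a tuple of bilinear maps, and such tuples are well-quasi-ordered by restriction. For tensors over a finite field this is a theorem of Blatter, Draisma and Rupniewski \cite{BDR}; we prove the elementary variant that we need. It follows that a large resolution contains a small one, though only as a block of a nonequivariant map, and only modulo $|G|^3$. We show that this is enough to split off a birational factor. The birational maps themselves come from Hilbert's Theorem 90, as in \cite{EM}, \cite{lenstra}, \cite{vosk}. The cancellation theorem is modeled on that of Bass \cite{bass}, and uses it.

Apart from $m=4|G|$, our constants are not made explicit. We do not determine the exceptional lattices for $p$-groups, and we do not settle the cyclic case of the conjecture (Remark~\ref{rem.general}).

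\section{Lattices and tori: generalities}
\label{sec.gen}

Throughout, $n=|G|>1$, and $R\subset\Q$ is the semilocal ring of fractions with denominator prime to $n$. A lattice is a $\Z G$-module that is free of finite rank over $\Z$. We write $M_R=M\otimes R$ and $M_\Q=M\otimes\Q$. The group $G$ acts trivially on $\Z^r$ and on $\A^r$.

\subsection{Stable equivalence}
\label{sect.stable}
A lattice is \emph{invertible} if it is a direct summand of a permutation lattice. We call $M$ \emph{quasi-permutation}, respectively \emph{quasi-invertible}, if there is an exact sequence
\[ 0\to M\to P\to F\to 0 \]
with $P$ permutation and $F$ permutation, respectively invertible. We write $M\sim M'$ if there are exact sequences
\begin{equation}
\label{eqn.stable}
0\to M\to C\to P\to 0,\qquad 0\to M'\to C\to Q\to 0,
\end{equation}
with $P$ and $Q$ permutation. We use the following facts \cite{CTS}, \cite{vosk}.
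\begin{itemize}
\item The tori ${}^KT_M$ and ${}^KT_{M'}$ are stably birational if and only if $M\sim M'$.
\item The \emph{flasque class} of $M$, that is, the class of $\Pic(X)$ modulo permutation summands, is additive in $M$ and is a complete invariant for $\sim$. It is trivial if and only if $M$ is quasi-permutation, and it is the class of an invertible lattice if and only if $M$ is quasi-invertible.
\end{itemize}
In particular, direct summands of quasi-invertible lattices are quasi-invertible. Over an infinite field, ${}^KT_M$ is retract rational if and only if $M$ is quasi-invertible \cite{saltman}.

\subsection{Birational equivalence}
We write
\[ M\approx M' \]
if $T_M$ and $T_{M'}$ are $G$-equivariantly birational over $k$. The actions need not be faithful. This relation is compatible with direct sums and preserves the kernel of the action. It implies that ${}^KT_M$ and ${}^KT_{M'}$ are birational. Twisting by $k(V)/k(V)^G$, for a faithful representation $V$, shows that it also implies $M\sim M'$.

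For lattices $N$ and $L$, the group $\Ext^1_G(N,L)=\rH^1(G,\Hom(N,L))$ is killed by $n$. So it does not change when we tensor with $R$, and it is functorial for $RG$-linear maps.

\begin{lemm}
\label{lem.move}
Let $M$ and $M'$ be extensions of $N$ by $L$, with classes $\xi,\xi'\in\Ext^1_G(N,L)$. Suppose that
\[ \xi-\xi'=h^*\eta, \]
where $A$ is invertible, $h\colon N_R\to A_R$ is $RG$-linear, and $\eta\in\Ext^1_G(A,L)$. Then $M\approx M'$.
\end{lemm}

\begin{proof}
Multiplying $h$ by an integer congruent to $1$ modulo $n$, we may assume that $h(N)\subset A$. Put $E=k(T_L)$, so that $L\subset E^\times$. We claim that
\[ \Ext^1_G(A,L)\to\Ext^1_G(A,E^\times) \]
is zero. It suffices to treat $A=\Z[G/H]$, where the map is $\rH^1(H,L)\to\rH^1(H,E^\times)$. Let $\bar H$ be the image of $H$ in $\mathrm{GL}(L)$. As $L$ is torsion-free, $\rH^1(H,L)=\rH^1(\bar H,L)$. So the map factors through $\rH^1(\bar H,E^\times)=0$.

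Hence the groups $E^\times M\subset k(T_M)^\times$ and $E^\times M'\subset k(T_{M'})^\times$ are isomorphic as $G$-equivariant extensions of $N$ by $E^\times$. Such an isomorphism extends to an equivariant isomorphism of $E$-algebras
\[ E\otimes_{k[L]}k[M]\cong E\otimes_{k[L]}k[M'].\qedhere \]
\end{proof}

In particular, an extension of a permutation lattice $P$ by $L$ is equivalent to $L\oplus P$ under $\approx$.

\begin{lemm}
\label{lem.column}
Let $a,a'\colon A\to Q$ and $b\colon B\to Q$ be maps of lattices, with $A$ permutation. If $(a-a')(A)\subset b(B)$, then the kernels of
\[ (a,b),\ (a',b)\colon A\oplus B\to Q \]
are equivalent under $\approx$.
\end{lemm}

\begin{proof}
Put $N=a^{-1}(b(B))=a'^{-1}(b(B))$. The two kernels are the pullbacks of
\[ 0\to\ker(b)\to B\to b(B)\to0 \]
along $-a|_N$ and $-a'|_N$. The difference of these maps extends to $A$, so Lemma~\ref{lem.move} applies.
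\end{proof}

A surjection of permutation lattices
\[ e\colon\Z[\Omega\sqcup\Omega'']\to\Z[\Omega'] \]
is \emph{standard} if it is induced by a surjection of $G$-sets $\Omega\to\Omega'$ and is zero on $\Omega''$. Every permutation lattice is the kernel of a standard surjection, with $\Omega=\Omega'=\emptyset$. The next statement is a form of the no-name lemma.

\begin{lemm}
\label{lem.noname}
Let $N$ be the kernel of a standard surjection. Let $L$ be a lattice such that every element of $G$ acting trivially on $L$ acts trivially on $N$. Then $L\oplus N\approx L\oplus\Z^{\rk N}$.
\end{lemm}

\begin{proof}
The torus $T_N=\G_m^{\Omega\sqcup\Omega''}/\G_m^{\Omega'}$ is $G$-birational to the affine space on which the coordinates in each fiber of $\Omega\to\Omega'$ add up to $1$. The action on this space is affine-linear and factors through the Galois group of $k(T_L)/k(T_L)^G$. By the multiplicative and additive forms of Hilbert's Theorem 90, it has invariant affine coordinates over $k(T_L)$.
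\end{proof}

\section{Restrictions of bilinear maps}
\label{sec.wqo}

\subsection{Systems}
Fix finite sets $I$, $J$ and finite abelian groups $E_{ij}$, for $i\in I$ and $j\in J$. A \emph{system} consists of free abelian groups $U_i$, $V_j$ of finite rank, and bilinear maps
\[ \beta_{ij}\colon U_i\times V_j\to E_{ij}. \]
It is a \emph{restriction} of a second system if there are homomorphisms $U_i\to U'_i$ and $V_j\to V'_j$ that pull back each $\beta'_{ij}$ to $\beta_{ij}$.

\begin{prop}
\label{prop.wqo}
In any infinite sequence of systems, some term is a restriction of infinitely many others.
\end{prop}

\begin{proof}
Consider all choices of an infinite subsequence, of subgroups $U_i^\circ\subset U_i$ and $V_j^\circ\subset V_j$ in its terms, of uniformly bounded index, and of subgroups $E_{ij}^\circ\subset E_{ij}$, independent of the term, such that $\beta_{ij}(U_i^\circ,V_j^\circ)\subset E^\circ_{ij}$. Make a choice for which $\sum|E_{ij}^\circ|$ is minimal.

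The maps
\[ U_i^\circ\to\Hom(V_j/V_j^\circ,E_{ij}/E_{ij}^\circ),\qquad V_j^\circ\to\Hom(U_i/U_i^\circ,E_{ij}/E_{ij}^\circ) \]
have kernels of bounded index. After shrinking $U_i^\circ$ and $V_j^\circ$, we may therefore assume that the $\beta_{ij}$ induce pairings
\[ U_i/U_i^\circ\times V_j/V_j^\circ\to E_{ij}/E_{ij}^\circ. \]
These quotients and pairings have finitely many isomorphism types. We pass to a subsequence and identify them for all terms. Minimality gives:

\smallskip
\noindent $(*)$ For each $c$, in all but finitely many terms, $\beta_{ij}(U',V')$ generates $E_{ij}^\circ$ whenever $U'\subset U_i^\circ$ and $V'\subset V_j^\circ$ have index at most $c$.
\smallskip

Fix bases of the groups $U_i$, $V_j$ of the first term. In a late term, choose a vector for each basis vector, with the same class in $U_i/U_i^\circ$ or $V_j/V_j^\circ$. The pairings of the chosen vectors are then correct up to errors in the $E_{ij}^\circ$. We remove the errors one at a time.

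Suppose that the error for $x\in U_i$ and $y\in V_j$ is to be removed. By $(*)$, we can successively choose at most $|E_{ij}|$ pairs $(u_t,v_t)\in U_i^\circ\times V_j^\circ$ whose values $\beta_{ij}(u_t,v_t)$ generate $E_{ij}^\circ$. We can require $u_t$ and $v_t$ to pair to zero with all the current vectors and with the members of all earlier pairs. Indeed, the number of these conditions is bounded in terms of the first term, so they cut out subgroups of bounded index. Replace $x$ by $x+\sum a_tu_t$ and $y$ by $y+\sum v_t$, with $a_t\in\Z$. This changes $\beta_{ij}(x,y)$ by $\sum a_t\beta_{ij}(u_t,v_t)$, which is an arbitrary element of $E_{ij}^\circ$. It changes no other pairing.

Hence the first term is a restriction of all sufficiently late terms.
\end{proof}

\subsection{Permutation lattices}
We write each permutation lattice as
\[ P=\bigoplus_H P(H)\otimes\Z[G/H], \]
where $H$ runs over representatives of the conjugacy classes of subgroups, and $P(H)$ is a free abelian group with trivial action. A \emph{matrix map} $P\to P'$ is one induced by homomorphisms $P(H)\to P'(H)$. It is equivariant. Its kernel, and the saturation of its image, are permutation summands with permutation complements.

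\begin{coro}
\label{cor.wqo}
Fix $q\ge1$, and consider an infinite sequence of additive maps
\[ \sigma\colon Q\oplus L\to P/qP, \]
with $P$ and $Q$ permutation lattices and $L$ free abelian of finite rank. There is a term $\sigma_0$ with the following property. For infinitely many terms $\sigma$, there are matrix maps $y\colon Q_0\to Q$ and $\pi\colon P\to P_0$, and an additive map $u\colon L_0\to L$, such that
\[ \pi\circ\sigma\circ(y\oplus u)=\sigma_0. \]
\end{coro}

\begin{proof}
The blocks of $\sigma$ are bilinear maps
\begin{align*}
Q(H)\times P(H')^\vee&\to\Hom_\Z(\Z[G/H],\Z[G/H'])\otimes\Z/q,\\
L\times P(H')^\vee&\to\Z[G/H']\otimes\Z/q.
\end{align*}
Apply Proposition~\ref{prop.wqo}.
\end{proof}

\section{Decomposition into products}
\label{sec.decomp}

\begin{theo}
\label{thm.decomp}
For every finite group $G$ there are finitely many quasi-invertible lattices $M_1,\dots,M_s$ such that every quasi-invertible lattice $M$ satisfies
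\[ M\approx M_1^{a_1}\oplus\dots\oplus M_s^{a_s} \]
for some integers $a_i\ge0$. The same holds with ``quasi-permutation'' in place of ``quasi-invertible''.
\end{theo}

When the Sylow subgroups of $G$ are cyclic, every lattice is quasi-invertible \cite{EM}, and the theorem applies to all tori.

\subsection{Splitting off a factor}
Fix exact sequences
\begin{equation}
\label{eqn.res}
0\to M_0\to P_0\xrightarrow{f_0}F_0\to0,\qquad 0\to M\to P\xrightarrow{f}F\to0,
\end{equation}
with $P_0$, $P$ permutation and $F_0$, $F$ invertible. A \emph{comparison} is a pair of $R$-linear maps
\[ \pi\colon P_R\to P_{0,R},\qquad w\colon P_{0,R}\to P_R, \]
such that $\pi$ and $fw$ are equivariant and $w(M_0)\subset M_R$. The map $w$ itself need not be equivariant.

\begin{lemm}
\label{lem.split}
If there is a comparison with $\pi w=1$, then $M\approx M'\oplus M''$ with $\rk M'=\rk M_0$.
\end{lemm}

\begin{proof}
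Put $L=M\cap\ker(\pi)$ and $N=M/L$, and let $\xi\in\Ext^1_G(N,L)$ be the class of $M$. The map $\pi$ induces an injection $j\colon N_R\to P_{0,R}$. Its image contains $\pi w(M_{0,R})=M_{0,R}$. Let
\[ M'=N\cap j^{-1}(M_{0,R}). \]
This is a saturated sublattice of $N$, and $j$ identifies $M'_R$ with $M_{0,R}$.

For $g\in G$, the map $gwg^{-1}-w$ is killed by $f$ and by $\pi$, so it takes values in $L_R$. This cocycle defines a class $\eta\in\Ext^1_G(P_0,L)$. The map $wj\colon M'_R\to M_R$ is an $R$-linear lift of the inclusion $M'_R\subset N_R$. Therefore $\xi$ and $j^*\eta$ have the same restriction to $M'$.

Let $\tilde M$ be the extension of $N$ by $L$ with class $\xi-j^*\eta$. By Lemma~\ref{lem.move}, $\tilde M\approx M$. The inclusion $M'\subset N$ lifts equivariantly to $\tilde M$, which gives an exact sequence of lattices
\begin{equation}
\label{eqn.tilde}
0\to M'\to\tilde M\to M''\to0.
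\end{equation}
The composite $\tilde M_R\to N_R\to P_{0,R}$ maps $M'_R$ isomorphically onto $M_{0,R}$. So, over $R$, the sequence \eqref{eqn.tilde} is the pullback of the first sequence in \eqref{eqn.res} along a map $M''_R\to F_{0,R}$. Since $F_0$ is invertible, Lemma~\ref{lem.move} gives $\tilde M\approx M'\oplus M''$.
\end{proof}

\subsection{From congruences to equalities}
Let $\Lambda\subset\Q G$ be a maximal $R$-order containing $RG$. We recall from \cite{reiner} that $n\Lambda\subset RG$, that $\Lambda$ contains the central idempotents of $\Q G$, and that $\Lambda$-lattices are projective. Since $R$ is semilocal, two $\Lambda$-lattices are isomorphic if their rational spans are.

\begin{lemm}
\label{lem.approx}
Assume that the multiplicity in $M_\Q$ of each simple $\Q G$-module is either equal to its multiplicity in $M_{0,\Q}$, or at least $(n+2)\rk P_0$. If there is a comparison with $\pi w\equiv1\pmod{n^3}$, then there is one with $\pi w=1$.
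\end{lemm}

\begin{proof}
Put
\[ \bar w=\frac1n\sum_{g\in G}gwg^{-1},\qquad\alpha=\pi\bar w. \]
Then $\alpha\equiv1\pmod{n^2}$, so $\alpha$ is an equivariant automorphism of $P_{0,R}$. Moreover, $\bar w(M_0)\subset M_\Q$, and $w-\bar w$ takes values in $M_\Q$, because $f\bar w=fw$.

Let $W\subset P_\Q$ be the $\Q G$-submodule generated by $w(P_0)$. Let $\epsilon\in\Lambda$ be the central idempotent corresponding to the simple modules whose multiplicities in $M_\Q$ and $M_{0,\Q}$ differ.

\smallskip
\noindent{\em Step 1: changing $\pi$ away from $W$.}
The lattice $Y=\Lambda P\cap M_\Q\cap\ker(\pi)$ is saturated in $\Lambda P$, hence a direct summand. Choose a $\Lambda$-linear projection $\Lambda P\to Y$. Write $Y=Y_1\oplus Y_2$, where $Y_1$ is the intersection of $Y$ with the image of $W$. The resulting projection $\Lambda P\to Y_2$ kills $W\cap\Lambda P$, and
\[ \rk M-\rk Y_2\le\rk P_0+\dim W\le(n+1)\rk P_0. \]
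By the hypothesis on multiplicities, $Y_2$ has a direct summand isomorphic to $\epsilon\Lambda P_0$. We obtain $\Lambda$-linear maps
\[ \iota\colon\epsilon\Lambda P_0\to Y,\qquad\delta\colon\Lambda P\to\epsilon\Lambda P_0, \]
with $\delta\iota=1$ and $\delta(W)=0$. Put $\pi'=\pi+n\delta$. This is an equivariant map $P_R\to P_{0,R}$, and $\pi'w=\pi w$, $\pi'\bar w=\alpha$.

\smallskip
\noindent{\em Step 2: if $x\in P_{0,R}\cap\pi'(M_\Q)$, then $n^2x\in\pi'(M_R)$.}
First, $n\iota(\epsilon x)\in P_R\cap M_\Q=M_R$, and
\[ \pi'(n\iota(\epsilon x))=n^2\epsilon x. \]
Next, $\bar w$ is injective and equivariant, so by the choice of $\epsilon$ it maps $(1-\epsilon)M_{0,\Q}$ onto $(1-\epsilon)M_\Q$. Hence $n(1-\epsilon)x=\alpha(x_0)$ for some $x_0\in M_{0,\Q}$. The left side lies in $P_{0,R}$, so $x_0\in M_{0,R}$. Then $n\bar w(x_0)\in M_R$, and
\[ \pi'(n\bar w(x_0))=n^2(1-\epsilon)x. \]

\smallskip
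\noindent{\em Step 3: changing $w$.}
The map $\pi w-\alpha=\pi'(w-\bar w)$ takes values in $n^2P_{0,R}\cap\pi'(M_\Q)$. By Step 2, it equals $\pi'v$ for some $R$-linear map $v\colon P_{0,R}\to M_R$. The pair $(\alpha^{-1}\pi',\,w-v)$ is a comparison, and its composite is $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.decomp}}
We claim that every quasi-invertible lattice of sufficiently large rank is equivalent under $\approx$ to a direct sum of two nonzero lattices. Suppose not, and take a sequence of nonzero counterexamples $M$ with ranks tending to infinity. We may assume that the multiplicity of each simple $\Q G$-module is either constant or tends to infinity along the sequence.

For each $M$, choose a sequence as in \eqref{eqn.res}, an additive section $s$ of $f$, and equivariant maps
\[ \rho\colon Q\to F,\qquad\kappa\colon F\to Q, \]
with $Q$ permutation and $\rho\kappa=1$. Consider the additive map
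\[ \sigma\colon Q\oplus M\to P,\qquad(x,z)\mapsto s\rho(x)+z. \]
It has the additive right inverse $\tau=(\kappa f,\,1-sf)$.

Apply Corollary~\ref{cor.wqo} with $q=n^3$. We find a term $M_0$ and, for infinitely many terms $M$, maps $y$, $u$, $\pi$ with
\[ \pi\sigma(y\oplus u)\equiv\sigma_0\pmod{n^3}. \]
Put $w=\sigma(y\oplus u)\tau_0\colon P_0\to P$. Then:
\begin{itemize}
\item $fw=\rho y\kappa_0f_0$ is equivariant;
\item $w(M_0)=u(M_0)\subset M$;
\item $\pi w\equiv\sigma_0\tau_0=1\pmod{n^3}$.
\end{itemize}
For $M$ late in the sequence, the hypothesis of Lemma~\ref{lem.approx} holds and $\rk M>\rk M_0$. Lemma~\ref{lem.split} now contradicts the choice of $M$. This proves the claim.

By \S\ref{sect.stable}, both summands in the claim are again quasi-invertible. By induction, every quasi-invertible lattice is equivalent to a sum of quasi-invertible lattices of bounded rank. There are finitely many of these, by the Jordan--Zassenhaus theorem.

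For the last assertion, let $\Sigma\subset\N^s$ be the monoid of those $a$ for which $\bigoplus M_i^{a_i}$ is quasi-permutation. If $a,a'\in\Sigma$ and $a\le a'$ coordinatewise, then $a'-a\in\Sigma$, by additivity of the flasque class. So $\Sigma$ is generated by its minimal nonzero elements. These are finite in number, by Dickson's lemma.\qed

\section{Cancellation}
\label{sec.cancel}

In this section the lattices are arbitrary.

\begin{theo}
\label{thm.cancel}
For every finite group $G$ there is an integer $m$ with the following properties. Let $M\sim M'$ be lattices of equal rank.
\begin{enumerate}
\item For every Galois extension $K/k$ with group $G$, the varieties ${}^KT_M\times\A^m$ and ${}^KT_{M'}\times\A^m$ are birational.
\item If $M$ and $M'$ are faithful, then $T_M\times\A^m$ and $T_{M'}\times\A^m$ are $G$-birational.
\item If $M$ is faithful and quasi-permutation, then $T_M\times\A^m$ is linearizable.
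\end{enumerate}
When $G$ is a $p$-group, one can take $m=4|G|$.
\end{theo}

The idea is to pass from $P$ to $Q$ in \eqref{eqn.stable} by exchanging summands of bounded rank.

\subsection{Exchange}
A map of lattices is \emph{$R$-surjective} if it becomes surjective after tensoring with $R$, or equivalently, modulo $n$.

\begin{lemm}
\label{lem.exchange}
There is an integer $b$, depending only on $G$, with the following property. Let $f\colon C\to P$ and $g\colon C\to Q$ be $R$-surjective maps to permutation lattices, with $Q\ne0$ and $\rk P\le\rk Q$. Then there are decompositions into permutation lattices
\[ P=P'\oplus P'',\qquad Q=Q'\oplus Q'', \]
such that $Q'\neq0$, $\rk P'\le\rk Q'\le b$, and the induced map $C\to P''\oplus Q'$ is $R$-surjective. For a $p$-group one can take $b=n$.
\end{lemm}

\begin{proof}
Suppose that there is no such $b$, and choose a counterexample for each $b=1,2,\dots$. In each, choose an additive map $s\colon P\to C$ with $fs\equiv1\pmod n$. The map
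\[ \sigma\colon P\oplus\ker(f)\to Q/nQ,\qquad(x,z)\mapsto g(s(x)+z), \]
is surjective. By Corollary~\ref{cor.wqo}, there is a term $\sigma_0$ such that infinitely many terms admit matrix maps $y\colon P_0\to P$ and $\pi\colon Q\to Q_0$ for which $\pi\sigma$ maps $y(P_0)\oplus\ker(f)$ onto $Q_0/nQ_0$.

Let $P'$ be the saturation of $y(P_0)$, let $Q''=\ker(\pi)$, and choose permutation complements $P''$ and $Q'$. The map $\pi\colon Q'\to Q_0$ is injective and $R$-surjective, hence an isomorphism modulo $n$. Thus
\[ \rk P'\le\rk P_0\le\rk Q_0=\rk Q'. \]
Modulo $n$, the subgroup $s(P')+\ker(f)$ of $C$ maps onto $Q'$ and maps to zero in $P''$. So $C\to P''\oplus Q'$ is $R$-surjective. For a term with $b\ge\rk Q_0$, this is a contradiction.

Now let $G$ be a $p$-group. Then $RG$ is a local ring, so $R$-surjectivity can be tested on coinvariants modulo $p$. The orbits in permutation bases of $P$ and $Q$ define two linearly independent families $I$ and $J$ of linear forms on $C_G\otimes\F_p$. If some $j\in J$ is not in the span of $I$, take $P'=0$, and let $Q'$ be spanned by the orbit $j$.

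Otherwise, the matrix expressing $J$ in terms of $I$ has a nonzero minor of size $|J|$. This gives an injection $\nu\colon J\to I$ such that $\nu(j)$ occurs in the expression of $j$. Since $\rk P\le\rk Q$, there is a $j$ for which the orbit $\nu(j)$ is no larger than the orbit $j$. Let $P'$ and $Q'$ be spanned by these two orbits.
\end{proof}

\subsection{Kernels}
We need to pass from $R$-surjective maps to surjective ones. We use the splitting and cancellation theorems of Serre and Bass, for the ring $\Z G$ \cite[Thms.~8.2 and 9.3]{bass}. For lattices $Y$, $Y'$ and $a\ge1$, they give:
\begin{itemize}
\item[(S)] If $(RG)^a$ is a direct summand of $Y_R$, then $(\Z G)^{a-1}$ is a direct summand of $Y$.
\item[(B)] If $(\Z G)^2$ is a direct summand of $Y$, and $Y\oplus(\Z G)^a\cong Y'\oplus(\Z G)^a$, then $Y\cong Y'$.
\end{itemize}

Let $\phi\colon C\to P$ be an $R$-surjective map to a permutation lattice. Choose a surjection $\rho\colon(\Z G)^a\to P$ with $a\ge3$, and let $Y$ be the kernel of $(\phi,\rho)\colon C\oplus(\Z G)^a\to P$. Over $R$, the map $\rho$ factors through $\phi$, so $Y_R\cong\ker(\phi)_R\oplus(RG)^a$. By (S), we can write
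\[ Y=Y_\phi\oplus(\Z G)^{a-3}, \]
where $Y_\phi$ has $(\Z G)^2$ as a direct summand. In particular $Y_\phi$ is faithful, and
\[ \rk Y_\phi=\rk C-\rk P+3n. \]
For a second choice $\rho'$, with kernel $Y'$, the kernel of $(\phi,\rho,\rho')$ is isomorphic both to $Y\oplus(\Z G)^{a'}$ and to $Y'\oplus(\Z G)^a$. So, by (B), the isomorphism class of $Y_\phi$ depends only on $\phi$. If $\phi$ is surjective, then
\begin{equation}
\label{eqn.Yphi}
Y_\phi\cong\ker(\phi)\oplus(\Z G)^3.
\end{equation}

\begin{lemm}
\label{lem.drop}
Let $P=P'\oplus P''$ be a sum of permutation lattices, and let $\phi''\colon C\to P''$ be the second component of $\phi$. Then $Y_{\phi''}\approx Y_\phi\oplus\Z^{\rk P'}$.
\end{lemm}

\begin{proof}
Using the second component of $\rho$ for $\phi''$, we get an exact sequence
\[ 0\to Y\to Y''\to P'\to0. \]
Since $\Ext^1_G(P',\Z G)=0$, the projection $Y\to(\Z G)^{a-3}$ extends to $Y''$. Its kernel there is an extension of $P'$ by $Y_\phi$, and is isomorphic to $Y_{\phi''}$ by (B). Apply Lemmas~\ref{lem.move} and~\ref{lem.noname}.
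\end{proof}

\subsection{Proof of Theorem~\ref{thm.cancel}}
For a lattice $Y$ and an integer $t\ge\rk Y$, put $Y[t]=Y\oplus\Z^{t-\rk Y}$. Let $S$, $P$, $Q$ be permutation lattices, and let
\[ \phi\colon C\to S\oplus P,\qquad\psi\colon C\to S\oplus Q \]
be $R$-surjective maps with the same component $C\to S$. We claim that
\begin{equation}
\label{eqn.claim}
Y_\phi[t]\approx Y_\psi[t]\qquad\text{for all }t\ge b+\max(\rk Y_\phi,\rk Y_\psi).
\end{equation}
We argue by induction on $\rk P+\rk Q$, and may assume that $\rk P\le\rk Q$. If $Q=0$, then $\phi=\psi$. Otherwise, apply Lemma~\ref{lem.exchange} to the restrictions of $\phi$ and $\psi$ to $\ker(C\to S)$. We obtain an $R$-surjective map
\[ \phi'\colon C\to S\oplus Q'\oplus P'', \]
with $\rk Y_{\phi'}\le\rk Y_\phi$. The maps $\phi$ and $\phi'$ have the common component $\phi''\colon C\to S\oplus P''$, and $\rk Y_{\phi''}\le\rk Y_\phi+b\le t$. By Lemma~\ref{lem.drop},
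\[ Y_\phi[t]\approx Y_{\phi''}[t]\approx Y_{\phi'}[t]. \]
The maps $\phi'$ and $\psi$ have the same component in $S\oplus Q'$, and the remaining summands $P''$, $Q''$ have smaller total rank. The inductive hypothesis gives $Y_{\phi'}[t]\approx Y_\psi[t]$, which proves \eqref{eqn.claim}.

Apply the claim, with $S=0$, to the two surjections in \eqref{eqn.stable}. By \eqref{eqn.Yphi},
\[ M\oplus(\Z G)^3\oplus\Z^b\approx M'\oplus(\Z G)^3\oplus\Z^b. \]
Put $m=3n+b$. Twisting gives (1), since the twist of $T_{\Z G}$ is rational. Lemma~\ref{lem.noname} gives (2). For (3), take $M'=\Z^{\rk M}$ and apply Lemma~\ref{lem.noname} on the left side only; the right side is a permutation lattice, and defines a linear action.\qed

\begin{coro}
\label{cor.rank}
Let $m$ be as in Theorem~\ref{thm.cancel}. Let $M\sim M'$ be lattices of equal rank, with $\rk M^G\ge m$ and $\rk (M')^G\ge m$. Then ${}^KT_M$ and ${}^KT_{M'}$ are birational. If $M$ and $M'$ are faithful, then $M\approx M'$. If $M$ is faithful and quasi-permutation, then $T_M$ is linearizable.
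\end{coro}

\begin{proof}
There is an equivariant surjection $M\to\Z^m$. Its kernel $L$ satisfies $L\sim M$, and is faithful if $M$ is. By Lemma~\ref{lem.move}, $M\approx L\oplus\Z^m$. Do the same for $M'$, and apply Theorem~\ref{thm.cancel} to the two kernels.
\end{proof}

In particular, a stably rational torus split by $K$ is rational as soon as it contains a split subtorus of dimension $m$. Likewise, a stably rational quasi-split connected reductive group, split by $K$ and with at least $m$ roots, is rational. Indeed, its big cell is the product of a torus split by $K$ with an affine space of dimension at least $m$.

\section{Groups of prime power order}
\label{sec.pgroup}

\begin{theo}
\label{thm.pgroup}
Let $G$ be a finite $p$-group. There is an integer $d$ such that the following hold for every lattice $M$ of rank at least $d$, and every Galois extension $K/k$ with group $G$.
\begin{enumerate}
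\item If ${}^KT_M$ is stably rational, then it is rational.
\item If the action on $T_M$ is faithful and stably linearizable, then it is linearizable.
\item If $M$ is quasi-invertible, and $M'\sim M$ has the same rank, then ${}^KT_M$ and ${}^KT_{M'}$ are birational. If both lattices are faithful, then $M\approx M'$.
\end{enumerate}
\end{theo}

These tori may be anisotropic. We will show that they nevertheless have a large affine space as a birational factor. By Theorem~\ref{thm.decomp}, it is enough to find such a factor in a high power of a fixed torus.

\subsection{Replacing a presentation}
The next statement holds for every finite group.

\begin{prop}
\label{prop.replace}
Let $f,e\colon P\to Q$ be two surjections between the same permutation lattices. Then there are an integer $r$ and a lattice $M'$ such that
\[ \ker(f)^r\approx\ker(e)\oplus M'. \]
\end{prop}

\begin{proof}
Let $y_1,\dots,y_r\colon Q\to Q^r$ be the inclusions of the summands. The lattice $\ker(f)^r$ is the kernel of the map $P^r\to Q^r$ with columns $y_1f,\dots,y_rf$. For $i=r,r-1,\dots,2$, in this order, replace the $i$th column by
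\[ c_i=y_if-y_{i-1}e. \]
At that moment, column $i-1$ has image $y_{i-1}(Q)$. So, by Lemma~\ref{lem.column}, the kernel does not change up to $\approx$.

Put $D_r=Q^r/\sum_{i=2}^rc_i(P)$, and let $\bar y_i\colon Q\to D_r$ be induced by $y_i$. We have $\bar y_if=\bar y_{i-1}e$. As $f$ and $e$ are surjective, all the $\bar y_i$ have the same image, so each is surjective. The natural maps $D_r\to D_{r+1}$ are therefore surjective, and are isomorphisms for large $r$. Let $D$ be their limit. Put
\[ z_i=\bar y_if\in\Hom_\Z(P,D),\qquad\text{so that}\qquad z_{i+1}=\bar y_ie, \]
and let $J$ be the subgroup generated by all the $z_i$.

For any finitely many integers $a_i$, the maps
\[ \sum a_iz_i=\Big(\sum a_i\bar y_i\Big)f,\qquad\sum a_iz_{i+1}=\Big(\sum a_i\bar y_i\Big)e \]
have the same image in $D$. Hence $z_i\mapsto z_{i+1}$ defines an endomorphism $\theta$ of $J$, and $\theta(z)$ has the same image as $z$ for all $z\in J$. For $t\ge1$, consider the subgroup of finite index
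\[ J_t=\{z\in J\mid z(P)\subset tD\}=J\cap t\Hom_\Z(P,D). \]
The map $\theta$ induces an injective, hence bijective, endomorphism of $J/J_t$. So $J=\theta(J)+J_t$ for all $t$. In the finitely generated abelian group $\Hom_\Z(P,D)/\theta(J)$, no nonzero element is divisible by every $t$. We conclude that $J=\theta(J)$.

Choose $r$ so large that $D_r=D$ and that $J$ is generated by the maps $\bar y_ie=\theta(z_i)$ with $i<r$. We can then write
\[ z_1-\bar y_re=\sum_{i<r}a_i\bar y_ie. \]
Put $y=y_r+\sum_{i<r}a_iy_i$. The map $y_1f-ye$ has image in $\sum_{i=2}^rc_i(P)$. By Lemma~\ref{lem.column}, we may replace the first column by $ye$. This column has image $y(Q)$, and
\[ Q^r=y(Q)\oplus Q^{r-1}. \]
By Lemma~\ref{lem.column} again, we may replace the other columns by their components in $Q^{r-1}$. The resulting map is block diagonal, with $e$ as its first block.
\end{proof}

\subsection{Affine factors}
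From now on, $G$ is a $p$-group.

\begin{lemm}
\label{lem.standard}
If there is a surjection $f\colon P\to Q$ of permutation lattices, then there is a standard one.
\end{lemm}

\begin{proof}
On coinvariants modulo $p$, the map $f$ is given by a matrix over $\F_p$, indexed by the orbits in the permutation bases of $P$ and $Q$. This matrix has a nonzero minor of size the number of orbits of $Q$. So we can assign to the orbits $G/H$ of $Q$ distinct orbits $G/H'$ of $P$, with nonzero matrix entries.

Such an entry is the sum of the coefficients of an $H'$-invariant element of $\Z[G/H]$. Since it is prime to $p$, the $p$-group $H'$ has a fixed point on $G/H$. So there is a surjection of $G$-sets $G/H'\to G/H$. Use these surjections, and send the remaining orbits of $P$ to zero.
\end{proof}

\begin{lemm}
\label{lem.power}
For every nonzero quasi-invertible lattice $M$, there are an integer $t$ and a lattice $L$ with $M^t\approx L\oplus\Z$.
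\end{lemm}

\begin{proof}
Take a sequence $0\to M\to P\to F\to0$, with $P$ permutation and $F$ invertible. The modules $\Z_p[G/H]$ are indecomposable. By the Krull--Schmidt theorem, $F\otimes\Z_p$ is a permutation module, so $F$ is in the genus of a permutation lattice $Q$. Lattices in the same genus have isomorphic powers \cite{jacobinski}. After replacing $M$ by a power, we may therefore assume that $M$ is the kernel of a surjection $f\colon P\to Q$ of permutation lattices.

Let $e\colon P\to Q$ be a standard surjection, as in Lemma~\ref{lem.standard}. Then $\ker(e)_\Q\cong M_\Q$, so the same elements of $G$ act trivially on $\ker(e)$ and on $M$. By Proposition~\ref{prop.replace} and Lemma~\ref{lem.noname},
\[ M^{r+1}\approx M\oplus\ker(e)\oplus M'\approx M\oplus\Z^{\rk M}\oplus M'.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.pgroup}]
Let $M_1,\dots,M_s$ be nonzero quasi-invertible lattices as in Theorem~\ref{thm.decomp}. Choose exponents $t_i$ for them by Lemma~\ref{lem.power}, and put
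\[ m=4|G|,\qquad d=m\sum_{i=1}^st_i\rk M_i. \]
Let $M$ be quasi-invertible of rank at least $d$, and write $M\approx\bigoplus M_i^{a_i}$. Then $a_i\ge mt_i$ for some $i$, and so
\[ M\approx L\oplus\Z^m \]
for some lattice $L$. The same applies to any $M'\sim M$ of the same rank. Corollary~\ref{cor.rank} now gives (3), and (1) is the case $M'=\Z^{\rk M}$. In (2), the lattice $M$ is quasi-permutation, and the last assertion of Corollary~\ref{cor.rank} applies.
\end{proof}

\begin{rema}
\label{rem.general}
Let $G$ be arbitrary and fix $K/k$. By Theorems~\ref{thm.decomp} and~\ref{thm.cancel}, assertion (1) of Theorem~\ref{thm.pgroup} holds for some $d$ if and only if each torus in the finite quasi-permutation list has a rational power. The step that fails in general is Lemma~\ref{lem.standard}. For $G$ cyclic of order $30$, removing the restriction to $p$-groups would require a power of the torus with character lattice $\Z[\zeta_{30}]$ to be rational. We do not know whether this is so.
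\end{rema}

\end{document}
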